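\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{assumption}[equation]{Assumption}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\gr}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{end}
\DeclareMathOperator{\map}{map}
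\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\Ig}{Ig}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\colim}{colim}

\begin{document}
\title{Rigidity of the $K(n)$-local stable homotopy category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A stable homotopy theory is rigid if it is determined by its triangulated homotopy category. We prove that the theory of $K(n)$-local spectra at a prime $p$ is rigid whenever $n^2+n>2p-2$, and that the triangulated category of compact objects already determines it. Rigidity was previously known only for $K(1)$ at the prime $2$, and for $n^2+n<2p-2$ the homotopy category is known to have an algebraic model. The main step compares a Toda bracket of length $2p$ with a characteristic class of a finite module over the ring of operations in Morava $E$-theory.
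\end{abstract}
\maketitle

\section{Introduction}

The homotopy category of a stable $\infty$-category is triangulated. The triangulation records Toda brackets, but in general it does not record mapping spectra. Schwede \cite{Sch07} proved that for spectra nothing is lost: the stable homotopy category has only one model.

For the category $\cK$ of $K(n)$-local spectra, with $n\geq1$, the answer depends on the prime. Ishak \cite{Ish} proved that $\cK$ is rigid for $n=1$ and $p=2$, and pointed out that the question is open at greater heights. Aamb{\o} \cite{Aam} proved that the homotopy category $h\cK$ has an algebraic model when $n^2+n<2p-2$. We prove rigidity when the opposite inequality holds. Write $\cK^\omega$ for the subcategory of compact objects.

\begin{thm}[Theorem \ref{thm:main}]\label{thm:main-intro}
Suppose that $n^2+n>2p-2$ or that $p=2$.
\begin{enumerate}
\item A small stable $\infty$-category whose homotopy category is triangulated equivalent to $h\cK^\omega$ is equivalent to $\cK^\omega$.
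\item A presentable stable $\infty$-category whose homotopy category is triangulated equivalent to $h\cK$ is equivalent to $\cK$.
\end{enumerate}
\end{thm}

This includes the $K(2)$-local categories at the primes $2$ and $3$. The only cases covered neither by Theorem \ref{thm:main-intro} nor by \cite{Aam} are those with $p$ odd and $n^2+n=2p-2$, beginning with $(p,n)=(7,3)$. We do not decide them.

Half of the proof is a criterion that holds at all heights and primes. We call a model \emph{nondegenerate} if $v_1$ acts nontrivially on the unit class of its version of Morava $E$-theory (Definition \ref{def:nondeg}).

\begin{thm}[Theorem \ref{thm:reconstruct}]\label{thm:reconstruct-intro}
Every nondegenerate model is equivalent to $\cK$.
\end{thm}

The other half shows that Toda brackets force every model to be nondegenerate in the stated range.

\subsection{Earlier work on rigidity}
Algebraic models for $E(n)$-local spectra at large primes are due to Bousfield, Franke, Pstr\k{a}gowski and Patchkoria; see \cite{PP} for the final result and its history. An asymptotic $K(n)$-local version preceding \cite{Aam} was proved in \cite{BSS}. Roitzheim \cite{Roi} proved $E(1)$-local rigidity at the prime $2$ and identified the action of $\alpha_1$ as the deciding issue at odd primes. Tensor-triangular variants are studied in \cite{BRW}. We do not assume any monoidal structure on a model.

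The division into a criterion and a detection step follows \cite{Sch07}. Schwede proves his criterion by induction on stems, and the height one arguments use the known homotopy groups of the local spheres. Neither method is available for general $n$. We instead recover $E$-theory from $p$-adic $K$-theory, in the manner of the Hattori--Stong theorem.

The use of Mac Lane cohomology for long Toda brackets in sparse ring spectra is due to Sagave \cite{Sag}. The idea of detecting $\alpha_1$ on objects killed by $p$ comes from Schwede's $p$-order \cite{Sch12}, and Section \ref{sec:three} adapts his example.

\subsection{Summary of setup and method}
Everything is $p$-local, so $S$ is the $p$-local sphere and $\Z$ means $\Z_{(p)}$. Tensor products of spectra and complexes are derived. Put $q=2p-2$ and $k=\F_{p^n}$, and let $\one=L_{K(n)}S$. Let $E$ be the Morava $E$-theory of the Honda formal group over $k$, so that
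\[ E_*=W(k)[[u_1,\dots,u_{n-1}]][u^{\pm1}],\qquad |u|=2, \]
and let $\m\subset E_0$ be the maximal ideal. For $X\in\cK$ we write $E_*X$ for $\pi_*L_{K(n)}(E\otimes X)$. The extended stabilizer group is $\G=D^\times/\langle p\rangle$, where $D$ is the central division algebra over $\Q_p$ of invariant $1/n$.

The detection step resembles Belmont and Kong's proof of Moss' theorem \cite{BK}. They form a bracket in a filtered object and then map it both to homotopy and to algebra. We do something similar for a sparse ring spectrum $B$ with connective cover $b$ and $R=\pi_0B$. A resolution $P_\bullet$ of an $R$-module $M$ is partially realized by a filtered $b$-module $x_\bullet$, and there are two comparisons
\[ P_\bullet\xleftarrow{\ R\otimes_b-\ }x_\bullet\xrightarrow{\ B\otimes_b-\ }X_\bullet. \]
The right side gives a Toda bracket, which every model shares. The left side expresses one component of this bracket as $\alpha_1\cdot o(M)^{p-1}$, where $o(M)$ is the obstruction to lifting $M$ modulo $p^2$. Sparseness is loosely analogous to the crossing differentials hypothesis. To reach the bound in Theorem \ref{thm:main-intro}, we need a finite module in only $2p$ variables with $o(M)^{p-1}\neq0$. We obtain one from the cyclotomic trace.

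\subsection{Outline}
Section \ref{sec:models} introduces models and nondegeneracy, and Section \ref{sec:reconstruct} proves Theorem \ref{thm:reconstruct-intro}. Section \ref{sec:comparison} compares the Toda bracket with its algebraic counterpart. Section \ref{sec:module} constructs the module on which we evaluate it. Section \ref{sec:applications} completes the proof. Sections \ref{sec:comparison} and \ref{sec:module} do not depend on Section \ref{sec:reconstruct}.

\section{The functors associated to a model}\label{sec:models}

We use the following standard facts.
\begin{itemize}
\item[(K1)] The compact objects of $\cK$ are the retracts of localizations of finite spectra of type at least $n$. Their homotopy groups, and the groups of maps between them, are finite. Any nonzero one generates $\cK^\omega$ as a thick subcategory. A dualizable object $X$ is compact if and only if each $E^iX$ is finite \cite[\S\S7--8]{HS}.
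\item[(K2)] The homotopy of the endomorphism spectrum $\End(E)$ is the completed twisted group ring $E_*\gr{\G}$ \cite{Hov}, and $E^0E$ is left noetherian \cite[\S5]{HS}.
\item[(K3)] The unit $\one$ lies in the thick subcategory generated by the positive $K(n)$-local smash powers of $E$ \cite[Chapter 8]{Rav}. These are pro-free $E$-modules, hence retracts of products of copies of $E$ \cite[Appendix A]{HS}.
\end{itemize}

\subsection{Objects of finite type}

\begin{definition}
A \emph{model} is a compactly generated stable $\infty$-category $\cC$ with a triangulated equivalence $\Phi\colon h\cK^\omega\to h\cC^\omega$.
\end{definition}

Let $\cC^f$ be the thick subcategory of objects $X$ such that $[V,X]$ is finite for all compact $V$. By (K1), $\cK^f$ contains $\one$, $E$ and the compact objects. The next lemma is a simple instance of recovering a triangulated category as a completion; compare \cite{CNS}.

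\begin{lemma}\label{lem:extend}
The functor $\Phi$ extends to a triangulated equivalence $h\cK^f\to h\cC^f$.
\end{lemma}
\begin{proof}
We describe $h\cC^f$ in terms of $h\cC^\omega$. The latter is essentially countable. By Brown--Adams representability \cite{Nee}, every cohomological functor on it is represented by an object of $\cC$, and every natural transformation is induced by a map. An object of $\cC^f$ represents a countable functor, so it is a sequential colimit of compact objects. Towers of finite groups have no $\lim^1$, so there are no nonzero phantom maps in $\cC^f$. Thus $h\cC^f$ is the category of cohomological functors with finite values, compatibly with suspension.

We claim that a triangle $X\to Y\to Z\to\Sigma X$ of such functors is distinguished if and only if it is a sequential colimit of distinguished triangles $X_i\to Y_i\to Z_i\to\Sigma X_i$ in $h\cC^\omega$. For one direction, write $X\to Y$ as a sequential colimit of maps between compact objects and take cofibers. For the other, complete $X\to Y$ to a distinguished triangle with third term $Z'$. The maps $Z_i\to Z'$ that complete $X_i\to X$ and $Y_i\to Y$ to a map of triangles form a tower of finite nonempty sets. A point of its limit gives a map of triangles, and $Z\to Z'$ is an isomorphism by the five lemma.
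\end{proof}

We keep the name $\Phi$ for the extension. For a finite spectrum $Y$ and for $Z\in\cK^f$, define
\[ FY=\Phi^{-1}(Y\otimes\Phi\one),\qquad UZ=\map_{\cC}(\Phi\one,\Phi Z). \]
These are exact functors of homotopy categories, with $FS=\one$ and $[FY,Z]\cong[Y,UZ]$. In particular $\pi_*UZ=\pi_*Z$.

\subsection{The nondegeneracy condition}
Let $\alpha_1$ generate $\pi_{q-1}S$, so that $\alpha_1=\eta$ when $p=2$. Let $v_1\in\pi_q(S/p)$ be a lift of $\alpha_1$. For a map $x\colon S\to X$, write $v_1\cdot x$ for the image of $v_1$ in $\pi_q(X/p)$.

\begin{definition}\label{def:nondeg}
Let $w=v_1\cdot1\in\pi_q(UE/p)=E_q/p$, where $1\in\pi_0UE=E_0$. The model is \emph{nondegenerate} if $w\neq0$, and \emph{degenerate} otherwise.
\end{definition}

Let $C=S\cup_{\alpha_1}e^q$. Then $\pi_{q-1}C=0$, and $\pi_qC\cong\Z$ is generated by a map $\gamma$ of degree $p$ on the top cell. The image of $v_1$ in $\pi_q(C/p)\cong\F_p$ is nonzero because $BP$ detects it. So if $\bar x\colon C\to X$ extends $x$, then
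\begin{equation}\label{eq:gamma}
v_1\cdot x\text{ is a unit multiple of the reduction of }\bar x\gamma\text{ modulo }p.
\end{equation}
For $a\in\pi_{q-1}\one$, let $e(a)\in H^1(\G;E_q)$ be its $e$-invariant, the class of the extension given by the $E$-homology of its cofiber.

\begin{lemma}\label{lem:e}
In a nondegenerate model, $E_*(F\gamma)$ is nonzero modulo $p$. In a degenerate model, $e(F\alpha_1)=0$.
\end{lemma}
\begin{proof}
Extend the unit of $E$ to $y\colon FC\to E$. By \eqref{eq:gamma}, the element $y\circ F\gamma\in E_q$ reduces to a unit multiple of $w$. The map $y$ gives a splitting $E_*FC=E_*\oplus E_*t$, in which the Hurewicz image of $F\gamma$ is the invariant element $y\circ F\gamma+pt$. If $w\ne0$, this is nonzero modulo $p$. If $w=0$, dividing it by $p$ gives an equivariant splitting.
\end{proof}

\section{Reconstruction of nondegenerate models}\label{sec:reconstruct}

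Let $\cE$ be the category of finite spectra with cells in even dimensions. Call an additive functor on $h\cE$ \emph{exact} if it takes cofiber sequences with all three terms in $\cE$ to short exact sequences.

\subsection{A characterization of $K$-theory}

\begin{lemma}\label{lem:KU}
Let $L$ be an exact functor from $h\cE$ to $\Z_p$-modules. Suppose that for every $j$ the module $L(S^{2j})$ is free of rank one and $L(\Sigma^{2j}\gamma)$ is nonzero modulo $p$. Then $L\cong KU_0(-)\otimes\Z_p$.
\end{lemma}
\begin{proof}
Extend $L$ by colimits to filtered colimits of objects of $\cE$. These include $BP$ and $KU$ \cite[\S2]{HS}. For even $t$ put $L_t(X)=L(\Sigma^{-t}X)$. If $\Lambda$ is $BP$ or $KU$ and $Y\in\cE$, then $Y\otimes\Lambda$ is a finite free $\Lambda$-module. So the unit of $\Lambda$ gives a natural map
\begin{equation}\label{eq:hur}
L_*(Y)\to L_*(Y\otimes\Lambda)\cong\Lambda_*Y\otimes_{\Lambda_*}L_*(\Lambda).
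\end{equation}
Let $x_t$ generate $L_t(S)$, and let $y_t\in L_t(BP)$ and $z_t\in L_t(KU)$ be its images.

Exactness shows that $L_t(S)$ is a summand of $L_t$ of each skeleton of $BP$. Hence $y_t\not\equiv0$ modulo $p$. Since $\gamma$ has degree $p$ on the top cell, the hypothesis says that $\gamma_*x_{t-q}$ is congruent to a unit multiple of $x_t$ in $L_t(C)$. Mapping $C$ to $BP$ gives
\begin{equation}\label{eq:period}
v_1y_{t-q}\equiv(\text{unit})\cdot y_t\pmod p.
\end{equation}
Thus $v_1^Ny_t\not\equiv0$ for all $N$ and $t$.

Suppose that $z_t\equiv0$. Then the unit of $KU$ factors through a map $f\colon S\to Y$ with $Y\in\cE$ and $f_*x_t\equiv0$. Let $a_1,\dots,a_r$ be the coordinates of $BP_*(f)(1)$ in a basis of $BP_*Y$. By \eqref{eq:hur}, $a_iy_t\equiv0$ for all $i$. The $a_i$ generate an invariant ideal of $BP_*/p$, which is nonzero because $1\in KU_0KU$ is not divisible by $p$. An element of least degree in this ideal is primitive, and the primitives of $BP_*/p$ are $\F_p[v_1]$. So some $v_1^N$ kills $y_t$ modulo $p$, a contradiction.

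Use Bott periodicity to regard every $z_t$ as an element of $L(KU)$. By \eqref{eq:period}, their reductions span at most $p-1$ different lines. An $\F_p$-vector space is not a union of $p-1$ hyperplanes, so some functional on $L(KU)/p$ is nonzero on all these lines. Since $L(KU)$ is torsion free, its $p$-completion is the completion of a free module, and the functional lifts to $L(KU)\to\Z_p$. Composing with \eqref{eq:hur} gives a natural map $L(Y)\to KU_0Y\otimes\Z_p$. It is an isomorphism on even spheres, and hence on $\cE$.
\end{proof}

\subsection{Invariant functions on the Igusa tower}
For $n>1$, $K$-theory is $K(n)$-acyclic, so we must reach height one algebraically. Given an $\F_p$-algebra $A$ with a formal group, let $\Ig_h(A)$ be the $A$-algebra classifying isomorphisms with the Honda group of height $h$. This construction commutes with base change. If the formal group has height exactly $h$, Lazard's theorem says that $\Ig_h(A)$ is the union of a tower of finite \'etale faithfully flat extensions. In particular $\Ig_1(E_0/p)$ is projective over $v_1^{-1}E_0/p$.

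We use Gross' monodromy theorem \cite{Gro}: for the universal deformation restricted to $p=u_1=\dots=u_{n-2}=0$, with $n\geq2$, the ring $\Ig_{n-1}(\bar k((u_{n-1})))$ is a field.

We do not claim the next lemma as new. It belongs to the study of invariants begun by Chai \cite{Cha}, and can also be deduced from the classification of invariant ideals announced in \cite{OAI}. We give a direct proof, using Torii's comparison of adjacent heights \cite{Tor}.

\begin{lemma}\label{lem:invariants}
We have $\Ig_1(E_0/p)^{\G}=\F_p$.
\end{lemma}
\begin{proof}
We induct on $n$. For $n=1$ the ring is a $\G$-torsor over $\F_p$. Let $n\geq2$, $A=E_0/p$ and $K=k((u_{n-1}))$. Write $k'$, $A'$ and $\G'$ for the analogues of $k$, $A$ and $\G$ at height $n-1$.

We first show that $\Ig_{n-1}(K)^\G=\F_p$. By Gross' theorem, each finite level of this tower is a local field with residue field $k$. If an element outside $k$ were invariant, then $\mathcal O_D^\times$ would fix a nonzero element $\varpi$ of the maximal ideal of some level. That level is finite over $k((\varpi))$, so a subgroup of finite index in $\mathcal O_D^\times$ would act trivially on $K$. Its elements would lift to automorphisms of the formal group over $k[[u_{n-1}]]$. This is impossible: they span a $\Z_p$-module of rank $n^2$, whereas the endomorphism ring of the generic fiber has rank at most $(n-1)^2$. So the invariants are $k^\G=\F_p$.

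Let $I=(u_1,\dots,u_{n-2})$. The ring $\Lambda_0=\Ig_{n-1}(K)\otimes_{\F_p}k'$ is a pro-\'etale $\G'$-torsor over $K$. Lift it to each $A[u_{n-1}^{-1}]/I^j$, and let $\Lambda$ be the limit. This is a finite product of complete regular local rings. It contains $A$ and has commuting actions of $\G$ and $\G'$.

The formal group over $\Lambda$ is a deformation of the Honda group of height $n-1$. By Lubin--Tate theory it is classified by a map $A'\to\Lambda$, which is $\G$-invariant and $\G'$-equivariant. The parameters of $A'$ generate $I\Lambda$, since both ideals cut out the locus of height $n-1$. Hence
\[ \operatorname{gr}_I\Lambda=\Lambda_0\otimes_{k'}\operatorname{gr}A'. \]
As $\Lambda_0^\G=k'$, successive approximation gives $\Lambda^\G=A'$.

By flatness there is an injection
\[ \Ig_1(A)\to\Ig_1(\Lambda)=\Ig_1(A')\otimes_{A'}\Lambda. \]
Its image is fixed by $\G'$. The group $\G$ acts on the right side through $\Lambda$ alone. Since $\Ig_1(A')$ is projective over $v_1^{-1}A'$ and $v_1$ is not a zero divisor in $\Lambda$, the $\G$-invariants of the right side are $\Ig_1(A')$. Therefore $\Ig_1(A)^\G\subseteq\Ig_1(A')^{\G'}=\F_p$.
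\end{proof}

\subsection{Recovering $E$-theory and the unit}
In this subsection the model is nondegenerate.

\begin{prop}\label{prop:morava}
There is an $E_0$-linear, $\G$-equivariant isomorphism $E_0FY\cong E_0Y$, natural in $Y\in h\cE$.
\end{prop}
\begin{proof}
Let $Q$ be the $p$-completion of $KU_0E$. It is torsion free, and $Q/p=\Ig_1(E_0/p)$ contains $E_0/p$. Lemma \ref{lem:invariants} gives $Q^\G=\Z_p$. It also shows that $Q^\G\to(Q/p)^\G$ is onto, so $H^1(\G;Q)$ has no $p$-torsion.

Let $T$ be either of the functors $E_0F(-)$ and $E_0(-)$. It is exact and takes values in finite free $E_0$-modules. Applying $T$ to maps $S^{2j}\to Y$ gives an equivariant map
\begin{equation}\label{eq:rational}
\bigoplus_j\pi_{2j}Y\otimes E_0(S^{2j})[1/p]\to T(Y)[1/p],
\end{equation}
which is an isomorphism by induction on cells. Put $L(Y)=(Q\otimes_{E_0}T(Y))^\G$.

We claim that $Q\otimes_{\Z_p}L(Y)\cong Q\otimes_{E_0}T(Y)$. For a sphere, a power of the Bott class identifies the right side equivariantly with $Q$. Attaching a cell gives, inductively, an extension of $Q$ by a sum of copies of $Q$. By \eqref{eq:rational} its class in $H^1(\G;-)$ is $p$-power torsion. So the extension splits, proving the claim.

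Since $Q$ is faithfully flat over $\Z_p$, the functor $L$ is exact. By Lemma \ref{lem:e} it satisfies the hypotheses of Lemma \ref{lem:KU}. The two versions of $L$ are therefore isomorphic, and we obtain a natural equivariant isomorphism
\[ Q\otimes_{E_0}E_0FY\cong Q\otimes_{E_0}E_0Y. \]
On a sphere this is multiplication by an element of $\Z_p^\times$. By naturality and \eqref{eq:rational}, after inverting $p$ it carries $E_0FY[1/p]$ onto $E_0Y[1/p]$. Finally, $T(Y)$ is the intersection of $T(Y)[1/p]$ with $Q\otimes_{E_0}T(Y)$, because $E_0/p\to Q/p$ is injective.
\end{proof}

\begin{lemma}\label{lem:UE}
The spectrum $UE$ is equivalent to $E$. There is an isomorphism of $E^0E$-modules $K(n)_*UE\cong K(n)_*E$ that preserves the class of $1$ up to a unit of $\F_p$.
\end{lemma}
\begin{proof}
Dualizing Proposition \ref{prop:morava} gives $[Y,UE]\cong[Y,E]$, naturally in $Y\in h\cE$. This is $E^0E$-linear by (K2) and continuity, and for $Y=S$ it is multiplication by an element of $\Z_p^\times$.

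If $X$ has even homotopy, then $BP_*X$ is even. It is the colimit of the groups of maps to $X$ from even shifts of duals of skeleta of $BP$. The $BP_*$-action and the Hurewicz map are induced by maps in $\cE$. We get an isomorphism $BP_*UE\cong BP_*E$ compatible with these structures and with $E^0E$.

By Landweber exactness, $BP_*E$ is flat over $BP_*$. Tensoring with $K(n)_*$ therefore proves the second assertion. Flatness also gives a natural transformation of homology theories
\[ (UE)_*V\to BP_*V\otimes_{BP_*}BP_*UE\cong(BP\otimes E)_*V\to E_*V. \]
It is an isomorphism for $V=S$, so it is represented by an equivalence.
\end{proof}

\begin{thm}\label{thm:reconstruct}
If $\cC$ is a nondegenerate model, then $\cC\simeq\cK$.
\end{thm}
\begin{proof}
Put $W_0=\one$. By (K2) we can choose triangles
\[ W_s\to I^s\to W_{s+1}\to\Sigma W_s \]
in which $I^s$ is a finite sum of copies of $E$ and $E^*I^s\to E^*W_s$ is onto. The connecting maps are zero on $E^*$. By (K3), the composite $\Sigma^{-N}W_N\to\one$ is null for some $N$. So $\one$ is in the thick subcategory generated by $E$, and $U\one$ is $K(n)$-local by Lemma \ref{lem:UE}.

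The complex $E^0I^\bullet$ is a resolution of $E_0$ by flat $E_0$-modules, so it remains exact modulo $\m$. Hence $K(n)_*I^\bullet$ is a resolution of $K(n)_*$. Put $H=K(n)_*U(-)$. By Lemma \ref{lem:UE}, the complex $H(I^\bullet)$ is also a resolution of $K(n)_*$, with augmentation induced by $S\to U\one\to UI^0$.

Suppress suspensions. For $s\geq1$, exactness at $H(I^s)$ shows that $H(W_s)$ is the sum of the images of $H(I^{s-1})$ and $H(W_{s+1})$. So $H(W_s)$ and $H(W_{s+1})$ have the same image in $H(W_{s-1})$. It follows that $H(W_1)$ and $H(W_N)$ have the same image in $H(\one)$, namely zero. Thus $H(\one)$ injects into the cycles of $H(I^0)$, and $S\to U\one$ is a $K(n)$-equivalence.

We have shown that the unit of the ring spectrum $U\one=\End(\Phi\one)$ is a $K(n)$-localization. So there is an exact equivalence of $\infty$-categories between the thick subcategories generated by $\Phi\one$ and by $\one$, matching these two objects. Let $V$ be a finite spectrum of type $n$. The object $FV$ is dualizable, and $E^*FV\cong(UE)^*V\cong E^*V$ is nonzero and degreewise finite. By (K1), $FV$ generates $\cK^\omega$, so $V\otimes\Phi\one$ generates $\cC^\omega$. The equivalence sends this object to $V\otimes\one$, and hence restricts to $\cC^\omega\simeq\cK^\omega$. Now pass to Ind-completions.
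\end{proof}

\section{Comparison statements}\label{sec:comparison}

In this section and the next, $p$ is odd. The goal of this section is Theorem \ref{thm:comparison}.

\subsection{Setup}
Let $R$ be a torsion free $\Z$-algebra, let $\bar R=R/p$, and let $M$ be a left $\bar R$-module. There is a cofiber sequence of $\bar R$-modules
\begin{equation}\label{eq:o}
\Sigma M\to M\otimes_\Z\F_p\to M\xrightarrow{o(M)}\Sigma^2M,
\end{equation}
whose second term is $\bar R\otimes_RM$. This term is also $\tau_{\le1}(\bar R\otimes_{R/p^2}M)$. So $o(M)$ is defined for any flat $\Z/p^2$-algebra lifting $\bar R$, and it is natural for restriction along maps of such algebras.

If $M'$ is a complex of $\bar R$-modules, an $R$-linear map $f\colon M\to M'$ extends to an $\bar R$-linear map on $M\otimes_\Z\F_p$. Let $\partial f$ be the restriction of this extension to $\Sigma M$. For a module $M'$, this defines a natural map
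\[ \partial\colon\Ext^s_R(M,M')\to\Ext^{s-1}_{\bar R}(M,M'). \]

Let $J$ be a torsion free $R$-bimodule, and let $v\in J/p$ commute with $R$. Its Bockstein $\delta v\colon R\to\Sigma J$ is the extension of bimodules given by the derivation $r\mapsto(r\tilde v-\tilde vr)/p$, where $\tilde v$ lifts $v$. If $J$ is flat as a right module, define
\begin{equation}\label{eq:c}
c(v,M)=(\delta v\otimes_RM)\circ o(M)^{p-1}\in\Ext^{2p-1}_{\bar R}(M,J\otimes_RM).
\end{equation}

\begin{assumption}\label{ass:B}
Let $B$ be an $\mathbb E_1$-ring whose homotopy is torsion free and concentrated in degrees divisible by $q$. Put $R=\pi_0B$ and $J=\pi_qB$, and assume that $J$ is flat as a right $R$-module. Let $M$ be a left $\bar R$-module with a resolution $(P_\bullet,d)$ by finitely generated free $R$-modules.
\end{assumption}

Put $v_B=v_1\cdot1\in J/p$. It commutes with $R$, because naturality gives $rv_B=v_1\cdot r=v_Br$.

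\subsection{The Toda bracket of a resolution}
A \emph{realization} of $P_{\le q}$ is a sequence $0=X_{-1}\to X_0\to\dots\to X_q$ of left $B$-modules with the following property. The cofiber of $X_{i-1}\to X_i$ is the $i$-fold suspension of a free module with $\pi_0=P_i$, and the connecting maps induce the differentials $d_i$.

Sparseness gives $\pi_iX_i=\ker d_i$ for $1\le i<q$, so a realization can be built inductively. At the last stage it gives an exact sequence
\begin{equation}\label{eq:chi}
0\to J\otimes_RM\to\pi_qX_q\to P_q\to\dots\to P_0\to M\to0.
\end{equation}
Let $\chi(X_\bullet)\in\Ext_R^{2p}(M,J\otimes_RM)$ be its class. It encodes the Toda bracket $\langle d_1,\dots,d_{2p}\rangle$ (compare \cite{Sag}), and its definition uses only the triangulated category.

Let $b=\tau_{\ge0}B$. There is a cofiber sequence of $R$-bimodules in spectra
\begin{equation}\label{eq:kappa}
\Sigma^{q+1}J\to\tau_{\le q+1}(R\otimes_bR)\to R\xrightarrow{\kappa}\Sigma^{2p}J.
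\end{equation}

\begin{lemma}\label{lem:filtered}
Some $R$-linear automorphism of $J\otimes_RM$ carries $\chi(X_\bullet)$ to $\kappa\otimes_RM$.
\end{lemma}
\begin{proof}
We lift the realization to $b$-modules $x_i$ with $B\otimes_bx_i=X_i$. Given $x_i$, the cofiber of $x_i\to X_i$ has homotopy in degrees at most $i-q$. So $\pi_ix_i=\pi_iX_i$, and the next attaching map lifts. For $x=x_q$ we have $\tau_{<q}x=M$, $\pi_qx=\pi_qX_q$ and $R\otimes_bx=P_{\le q}$.

Apply $R\otimes_b-$ to $\tau_{\ge q}x\to x\to M$ and truncate. This gives a cofiber sequence
\[ \Sigma^q\pi_qX_q\to P_{\le q}\to\tau_{\le q+1}(R\otimes_bM). \]
Its third term is therefore the complex $\pi_qX_q\to P_q\to\dots\to P_0$, whose $k$-invariant is the class of \eqref{eq:chi} up to sign. Tensoring \eqref{eq:kappa} with $M$ identifies the same $k$-invariant with $\kappa\otimes_RM$.
\end{proof}

\subsection{Computing the bracket}
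We use B\"okstedt's calculations \cite{Bok}. The homotopy of $\THH(\Z)$ below degree $4p-1$ consists of $\Z$ in degree $0$ and $\Z/p$ in degree $2p-1$. Also $\THH_*(\F_p)=\F_p[\mu]$, and $\mu$ maps to the degree two generator of the divided power algebra $\HH_*(\F_p/\Z)$.

For $\Z$-algebras $\Lambda$ and $\Lambda'$, call modules over $\Lambda\otimes_S\Lambda'^{op}$ \emph{spectral} bimodules, and modules over $\Lambda\otimes_\Z\Lambda'^{op}$ \emph{linear} bimodules. Put $\Z^e=\Z\otimes_S\Z$. Spectral bimodules form a $\Z^e$-linear category, and linear bimodules are the modules in it over the $\Z^e$-algebra $\Z$.

A module $V$ over $\THH(\Z)=\Z\otimes_{\Z^e}\Z$ is a $\Z$-bimodule in $\Z^e$-modules. It therefore acts on linear bimodules by $V\star X=V\otimes_\Z X$. We have $\Z\star X=X$, and $\THH(\Z)\star X$ is the free linear bimodule on the underlying spectral bimodule of $X$. Put $\Theta=\tau_{\le2p-1}\THH(\Z)$. There are maps of $\THH(\Z)$-modules
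\[ \Sigma^{2p-1}\Z\xrightarrow{\rho}\Sigma^{2p-1}\Z/p\xrightarrow{\lambda}\Theta\to\Z, \]
where $\rho$ is reduction and the last two maps form a cofiber sequence. The unit of the adjunction gives a spectral map $s_X\colon X\to\Theta\star X$.

Tensoring on either side with a linear bimodule is a $\Z^e$-linear functor that preserves colimits. So it commutes with $V\star-$, naturally in $V$, and with $s$. Regarding $M$ as a linear $(R,\F_p)$-bimodule, we obtain
\begin{equation}\label{eq:slide}
(V\star R)\otimes_RM\simeq V\star M\simeq M\otimes_{\F_p}(V\star\F_p),\qquad
s_R\otimes M\simeq s_M\simeq M\otimes s_{\F_p}.
\end{equation}
By adjunction and connectivity, $\kappa=\kappa's_R$ for a linear map $\kappa'\colon\Theta\star R\to\Sigma^{2p}J$.

\begin{lemma}\label{lem:kappa}
The composite $\kappa'\lambda\rho$ is a unit multiple of $\Sigma^{2p-1}\delta v_B$.
\end{lemma}
\begin{proof}
The map $\kappa'\lambda$ is an element of the bimodule group $\Ext^1(R/p,J)$, which the Bockstein identifies with $\Hom(R/p,J/p)$. So it corresponds to an element $v\in J/p$ commuting with $R$, and $\kappa'\lambda\rho$ is $\pm\delta v$. To find $v$, we may restrict along $\Z\to R$ to $\Ext^1_\Z(\Z/p,J)=J/p$.

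Let $I$ be the fiber of $\Z^e\to\Z$, so that $\tau_{\le q+1}I=\Sigma^q\Z/p$. The map $\Z^e\to R\otimes_bR$ induces $\phi\colon I\to\Sigma^{q+1}J$, and the restriction of $\kappa$ is $\Z\to\Sigma I\to\Sigma^{2p}J$. Moreover $\tau_{\ge1}\THH(\Z)\simeq\Z\otimes_{\Z^e}\Sigma I$, and this agrees with $\Sigma I$ through degree $2p$. Hence, up to a unit, $v$ is the image under $\phi$ of a generator of $\pi_{q+1}(I/p)=\F_p$.

Identify $I$ with $\Z\otimes_S\cof(S\to\Z)$. Then $\phi$ is obtained by truncating the map to $R\otimes_b\cof(b\to R)$. The generator is the Hurewicz image of
\[ v_1\in\pi_q(S/p)=\pi_{q+1}(\cof(S\to\Z)/p). \]
The image of this class in $\pi_{q+1}(\cof(b\to R)/p)=\pi_q(b/p)$ is $v_B$.
\end{proof}

The free linear $\F_p$-bimodule sits in a cofiber sequence
\[ \Sigma\F_p\to\F_p\otimes_\Z\F_p\to\F_p\xrightarrow{o}\Sigma^2\F_p. \]
It follows that the graded ring of linear bimodule endomorphisms of $\F_p$ is $\F_p[o]$. Applying $M\otimes_{\F_p}-$ to this sequence gives \eqref{eq:o}. Regard $s_{\F_p}$ as a map of left modules, and extend it to a linear bimodule map $\sigma\colon\F_p\otimes_\Z\F_p\to\Theta\star\F_p$.

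\begin{lemma}\label{lem:sigma}
The restriction of $\sigma$ to $\Sigma\F_p$ is a unit multiple of $\lambda\rho\circ o^{p-1}$.
\end{lemma}
\begin{proof}
The ring $\F_p[o]$ is concentrated in even degrees. So the restriction lifts through $\lambda$, and then through $\rho$. It thus equals $\epsilon\lambda\rho\circ o^{p-1}$ for some $\epsilon\in\F_p$.

If $\epsilon=0$, then $\sigma$ factors through a linear section of $\Theta\star\F_p\to\F_p$. Then $o^p$ remains nonzero on $\Theta\star\F_p$, which by adjunction means that it is nonzero as a spectral map. But the forgetful map from linear to spectral maps $\F_p\to\Sigma^{2p}\F_p$ is dual to $\THH_{2p}(\F_p)\to\HH_{2p}(\F_p/\Z)$. This is zero, since $\mu^p$ maps to zero.
\end{proof}

\begin{thm}\label{thm:comparison}
Under Assumption \ref{ass:B}, for every realization $X_\bullet$ we have $\partial\chi(X_\bullet)=0$ if and only if $c(v_B,M)=0$. Consequently, the vanishing of $c(v_B,M)$ is preserved by any triangulated equivalence between categories of perfect modules that takes $B$ to another ring spectrum $B'$.
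\end{thm}
\begin{proof}
By \eqref{eq:slide}, $\kappa\otimes M=(\kappa'\otimes M)s_M$. The first factor is $\bar R$-linear, and the $\bar R$-linear extension of $s_M$ is $M\otimes_{\F_p}\sigma$. By Lemmas \ref{lem:sigma} and \ref{lem:kappa}, up to units,
\[ \partial(\kappa\otimes M)=(\kappa'\lambda\rho\otimes M)\circ o(M)^{p-1}=c(v_B,M). \]
Now apply Lemma \ref{lem:filtered}, noting that every $R$-linear automorphism of $J\otimes_RM$ is $\bar R$-linear. For the last assertion, the equivalence identifies $\pi_*B$ with $\pi_*B'$ and takes a realization to a realization with the same sequence \eqref{eq:chi}.
\end{proof}

\section{A module with nonzero bracket}\label{sec:module}

\subsection{Modules over a polynomial ring}
Let $A$ be a torsion free commutative ring and $L$ a flat $A$-module, and use bars for reduction modulo $p$. Let $T=\bar A\oplus\Sigma\bar L$ be the trivial square-zero extension. Tensoring $o$ with $A$ gives a bimodule map $\bar A\to\Sigma^2\bar A$, which induces $o(N)$ on each $\bar A$-module $N$. Consider the $T$-bimodule map
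\[ f\colon T\to\bar A\xrightarrow{o^{p-1}}\Sigma^q\bar A. \]
Using the Dennis trace on nonconnective $K$-theory, define
\[ t\colon K(T)\to\THH(T)\xrightarrow{f}\Sigma^q\THH(T;\bar A)\to\Sigma^q\bar A\otimes_T\bar A\to\Sigma^{2p}\bar L. \]
The third map passes to Hochschild homology relative to $\bar A$. The fourth is the projection of $\bar A\otimes_T\bar A=\bigoplus_{i\geq0}(\Sigma^2\bar L)^{\otimes i}$ onto weight one. The map $t$ is natural in the pair $(A,L)$.

\begin{lemma}\label{lem:trace}
For $(A,L)=(\Z,\Z)$, the map $t\colon K_{2p}(T)\to\F_p$ is onto.
\end{lemma}
\begin{proof}
Here $T$ is the $\F_p$-algebra of the pointed monoid $S^0\vee S^1$. The weight decomposition of the cyclic bar construction gives $\THH(T)=\THH(\F_p)\oplus\bigoplus_{i\ge1}Y_i$, compatibly with the action of the circle $\T$. The summand $Y_i$ is $(2i-1)$-connective, $Y_1=\THH(\F_p)\otimes\T_+\otimes S^1$, and the Frobenius $\varphi$ multiplies weights by $p$. The relative $K$-groups of $T\to\F_p$ are finite $p$-groups. By the Dundas--Goodwillie--McCarthy theorem \cite{DGM} and the formula for $\TC$ in \cite{NS}, the relative $K$-theory is the fiber of
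\[ \varphi-\mathrm{can}\colon\prod_{i\ge1}Y_i^{h\T}\to\prod_{i\ge1}Y_i^{t\T}. \]

Let $\varepsilon$ generate $\pi_1T$, and let $\xi_0\in\pi_{2p}Y_1^{h\T}$ be the circle transfer of $\mu^{p-1}\varepsilon$. Its underlying class is $\mu^{p-1}d\varepsilon$, where $d$ is Connes' operator. We have $\mathrm{can}(\xi_0)=0$ because $Y_1^{t\T}=0$. In weight $i$, the fiber of $\mathrm{can}$ is $\Sigma(Y_i)_{h\T}$, which is $2i$-connective. So $\mathrm{can}$ is onto on $\pi_{2p}$ for $i\geq p$. We can thus choose $\xi_r$ of weight $p^r$ with $\mathrm{can}(\xi_r)=\varphi(\xi_{r-1})$ for all $r\geq1$. The family $(\xi_r)$ lifts to some $\xi\in K_{2p}(T)$.

Only weight one contributes to $t(\xi)$. The class $d\varepsilon$ generates $\pi_2(\F_p\otimes_T\F_p)$, and $o^{p-1}$ is nonzero on $\mu^{p-1}$ because $\mu^{p-1}$ generates $\HH_q(\F_p/\Z)$. Hence $t(\xi)\neq0$.
\end{proof}

\begin{prop}\label{prop:N}
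There is a finite length $\F_p[x_1,\dots,x_{2p}]$-module $N$, supported at the origin, with $x_1o(N)^{p-1}\neq0$.
\end{prop}
\begin{proof}
Take $A=L=\Z[x_1,\dots,x_{2p}]$, and let $\cP$ be the category of perfect $T$-modules supported at the origin. Apply $t$ to the cube obtained by inverting subsets of the variables, and take total fibers. By localization and Zariski descent \cite{TT,BGT}, this gives
\[ t\colon K_0(\cP)\to H^{2p}_{(x)}(\bar A). \]
Let $A'=A[x_1^{-1},\dots,x_{2p}^{-1}]$. Push the class of Lemma \ref{lem:trace} forward along the map $(\Z,\Z)\to(A',A')$ that sends the module generator to $1/(x_1^2x_2\cdots x_{2p})$. Then apply the boundary map from $\pi_{2p}$ of the last vertex to $\pi_0$ of the total fiber. This shows that the class of $1/(x_1^2x_2\cdots x_{2p})$ is in the image of $t$. That class is not killed by $x_1$, so $x_1t\neq0$.

Suppose that the proposition is false. Let $\tilde N\in\cP$ and put $N=\bar A\otimes_T\tilde N$. The map $x_1t$ factors through $\THH_0$ of $\cP$ with coefficients in the bimodule given by $\Sigma^q\bar A\otimes_T-$. In that group, $[\tilde N]$ is sent to the trace of
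\[ x_1f\otimes\tilde N\colon\tilde N\to N\xrightarrow{x_1o(N)^{p-1}}\Sigma^qN. \]
So $x_1t[\tilde N]=0$ whenever $N$ has homology in a single degree. This applies in particular to the Koszul complexes $T/(x_1^\ell,\dots,x_{2p}^\ell)$.

In general, $N$ has finite length homology in some range of degrees $[r,s]$, and $\pi_r\tilde N=\pi_rN$. Since $\tilde N$ is supported at the origin, every map $\Sigma^rT\to\tilde N$ extends over a shifted Koszul complex for large $\ell$. If $r<s$, choose a map from a finite sum of these that is onto on $\pi_r$. Passing to its cofiber shrinks the range to $[r+1,s]$ and does not change $x_1t$. By induction $x_1t=0$, a contradiction.
\end{proof}

\subsection{Modules over the ring of operations}
Assume now that $n^2+n\geq2p+2$. In particular $n\geq2$, so $v_1=u_1u^{p-1}$ in $E_q/p$.

Let $\Gamma$ be the quotient of $\G$ by the central subgroup $\F_p^\times\subset\Z_p^\times$. The ring spectrum $E'=E^{h\F_p^\times}$ is the summand of $E$ with homotopy $\bigoplus_iE_{qi}$. Put $B=\End(E')$. By (K2), its homotopy is $\bigoplus_iE_{qi}\gr{\Gamma}$. So $B$ satisfies Assumption \ref{ass:B}, with
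\[ R=E_0\gr{\Gamma},\qquad J=E_q\gr{\Gamma},\qquad v_B=v_1. \]
The last equality follows from the map $E'\to B$ adjoint to multiplication. The ring $R$ is left noetherian, so any finite $\bar R$-module can serve as $M$.

Let $z\in\Gamma$ be the image of $1+p$. It is central in $R$ and acts on $E_q$ by $(1+p)^{\pm(p-1)}$. Let $\Gamma_m$ be the group of elements of $1+p^m\mathcal O_D$ of reduced norm one. For large $m$ it is a uniform pro-$p$ group of dimension $n^2-1$, and $\Gamma_m/\Gamma_{2m}\cong(\Z/p^m)^{n^2-1}$. Put $R_m=E_0\gr{\Gamma_m}$.

The next lemma rests on the fact that $R_m$ approximates a power series ring in
\[ d=(n-1)+(n^2-1)\geq2p \]
variables.

\begin{lemma}\label{lem:transfer}
For some $m$ there is a finite $\bar R_m$-module $N_m$ with $u_1o(N_m)^{p-1}\neq0$. It can be chosen so that $u_1\colon N_m\to N_m$ and $u^{p-1}\otimes-\colon N_m\to E_q\otimes_{E_0}N_m$ are $R_m$-linear.
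\end{lemma}
\begin{proof}
Extend scalars to $k$ in Proposition \ref{prop:N}, and let the extra variables act by zero. This gives a module $N$ over $k[x]=k[x_1,\dots,x_d]$. It still has $x_1o(N)^{p-1}\ne0$, as one sees by restricting to the first $2p$ variables.

For each $m$, choose a basis $g_n,\dots,g_d$ of $\Gamma_m/\Gamma_{2m}$. For fixed $\ell$ and all large $m$, there is a surjective ring map
\begin{equation}\label{eq:approx}
R_m\to(W(k)/p^2)[x]/(x)^\ell,\qquad u_i\mapsto x_i,\quad g_i\mapsto1+x_i.
\end{equation}
Indeed, for large $m$ the group $\Gamma_m$ acts trivially on $E_0/\m^{\ell+2}$, and $(1+x_i)^{p^m}=1$ in the target. So each finite length $k[x]$-module $V$ supported at the origin gives an $\bar R_m$-module $V_m$ for all large $m$.

For two such modules, $\Ext_{k[x]}$ is the colimit over $\ell$ of $\Ext_{k[x]/(x)^\ell}$. Fix a nonprincipal ultrafilter $\mathcal U$ on the set of indices $m$. Restriction gives maps to the ultraproduct,
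\begin{equation}\label{eq:ultra}
\Ext^s_{k[x]}(V,V')\to\prod\nolimits_{\mathcal U}\Ext^s_{\bar R_m}(V_m,V'_m),
\end{equation}
which respect composition and long exact sequences.

We claim that these are isomorphisms. By the five lemma it suffices to treat $V=V'=k$. Consider the multiplicative spectral sequence
\[ H^*(\Gamma_m;\Ext^*_{E_0/p}(k,k))\Longrightarrow\Ext^*_{\bar R_m}(k,k). \]
For large $m$ the action on the coefficients is trivial. The cohomology of a uniform group is exterior on $H^1$ \cite{Laz}, so the $E_2$-page is exterior on $d$ classes of total degree one. By \eqref{eq:approx} with $\ell=2$, the $d$-dimensional space $\Ext^1_{k[x]}(k,k)$ injects into the abutment. So all the generators survive and the spectral sequence collapses. The abutment has dimension $2^d$ and is generated by the image of that space. This proves the claim.

Since \eqref{eq:approx} is defined modulo $p^2$, the map \eqref{eq:ultra} takes $x_1o(N)^{p-1}$ to the family of classes $u_1o(N_m)^{p-1}$. These are therefore nonzero for infinitely many $m$. The linearity assertions hold for all large $m$, because a fixed power of $\m$ kills every $N_m$.
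\end{proof}

\begin{prop}\label{prop:M}
There is a finite $\bar R$-module $M$ with $(z-1)M=0$ and $c(v_1,M)\neq0$.
\end{prop}
\begin{proof}
Let $N=N_m$ be as in Lemma \ref{lem:transfer}. The subgroup $\Gamma^+=z^{\Z_p}\times\Gamma_m$ is open in $\Gamma$. Put
\[ R^+=E_0\gr{\Gamma^+}=R_m[[z-1]],\qquad J^+=E_q\gr{\Gamma^+}. \]
Let $z$ act trivially on $N$, and take $M=R\otimes_{R^+}N$. The ring $R$ is finite free over $R^+$, and $J^+$ is a summand of $J$ as an $R^+$-bimodule. By adjunction, the group containing $c(v_1,M)$ has a summand
\[ \Ext^{2p-1}_{\bar R^+}(N,J^+\otimes_{R^+}N). \]
The component of $c(v_1,M)$ in it is the class $c(v_1,N)$ formed over $R^+$. Identify $J^+\otimes_{R^+}N$ with $N$ using $u^{p-1}$.

The Koszul resolution for $z-1$ gives a splitting
\[ \Ext^s_{\bar R^+}(N,N)=\Ext^s_{\bar R_m}(N,N)\oplus\Ext^{s-1}_{\bar R_m}(N,N) \]
of right modules over $\Ext^*_{\bar R_m}(N,N)$. For $s=1$, the second component of an extension is the map from the quotient to the submodule induced by $z-1$. For $\delta v_1\otimes N$, this map is given by $(z\tilde v_1-\tilde v_1z)/p$. That element is a unit multiple of $\tilde v_1z$, so the map is a unit multiple of $u_1$. The class $o(N)$ over $R^+$ is restricted from $R_m$. Thus the second component of $c(v_1,N)$ is a unit multiple of $u_1o(N_m)^{p-1}$, which is nonzero.
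\end{proof}

\section{Application to rigidity}\label{sec:applications}

Fix a model $\cC$ and put $a=F\alpha_1\in\pi_{q-1}\one$. Write $i$ and $j$ for the inclusion of the bottom cell and the projection to the top cell of a mod $p$ Moore object. Since $F$ is exact, we can identify $F(S/p)$ with $\one/p$ compatibly with $i$ and $j$.

\subsection{The range $n^2+n\geq2p+2$}
Let $p$ be odd, and keep the notation of Section \ref{sec:module}. An element of $J/p$ is a finitely additive measure on the compact open subsets of $\Gamma$, with values in $E_q/p$. Its total mass is its value on $1\in E_0$.

\begin{lemma}\label{lem:center}
If $v\in J/p$ commutes with $R$ and has total mass zero, then $v=v'(z-1)$ for some $v'\in J/p$ that commutes with $R$.
\end{lemma}
\begin{proof}
Right multiplication by $z-1$ is an injective bimodule endomorphism of $J/p$. Its cokernel is the module of measures on $\bar\Gamma=D^\times/\Q_p^\times$. So it suffices to show that the image $\bar v$ of $v$ in this cokernel is zero. Since the total mass is zero, it suffices to show that $\bar v$ vanishes on the complement $O$ of each open normal subgroup.

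Suppose not, and take the largest $r$ such that all values of $\bar v|_O$ lie in $\m^r(E_q/p)$. Reducing modulo $\m^{r+1}$ gives a nonzero measure $\nu$ on $O$ with values in a finite $\F_p$-vector space. An open normal pro-$p$ subgroup acts trivially on that space. Since $v$ commutes with $\Gamma$, the measure $\nu$ is invariant under conjugation by this subgroup. Choose a smaller open normal subgroup $H$ and a coset $gH\subset O$ with $\nu(gH)\neq0$.

For each open normal subgroup $H'\subset H$, conjugation by $H$ permutes the $H'$-cosets in $gH$. Nontrivial orbits contribute zero to $\nu(gH)$, so there is a fixed coset. By compactness, some element of $gH$ centralizes $H$. This element acts trivially on the Lie algebra $D/\Q_p$, so it is the identity of $\bar\Gamma$. That contradicts $1\notin O$.
\end{proof}

\begin{prop}\label{prop:odd}
If $p$ is odd and $n^2+n\geq2p+2$, then every model is nondegenerate.
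\end{prop}
\begin{proof}
Let $B'=\End_\cC(\Phi E')$. The thick subcategory generated by an object is opposite to the category of perfect left modules over its endomorphism ring. So $\Phi$ gives an equivalence as in Theorem \ref{thm:comparison}. For the module $M$ of Proposition \ref{prop:M}, it follows that $c(v_{B'},M)\neq0$.

Precomposition with the unit of $E'$ is a map of spectra $B'\to UE'$. It shows that the total mass of $v_{B'}$ is $w$. If $w=0$, then $v_{B'}=v'(z-1)$ by Lemma \ref{lem:center}. Hence $\delta v_{B'}$ is the composite of $\delta v'$ with right multiplication by $z-1$ on $J$. The latter map becomes zero after tensoring with $M$. So $c(v_{B'},M)=0$, a contradiction.
\end{proof}

\subsection{The prime $2$}

\begin{prop}\label{prop:two}
If $p=2$, then every model is nondegenerate.
\end{prop}
\begin{proof}
On $S/2$ we have $2\cdot\mathrm{id}=i\eta j$. Applying $F$ and applying $L_{K(n)}$ give $iaj=2\cdot\mathrm{id}=i\eta j$ on $\one/2$. So $i(a-\eta)=2x=i\eta jx$ for some $x\in\pi_1(\one/2)$. With $y=jx$, this says that
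\[ a\in\eta+\eta y+2\pi_1\one. \]
Since $2y=0$, the image of $y$ in $E_0$ is zero, and so $e(\eta y)=0$. The group $H^1(\G;E_2)$ is killed by $2$, because the central element $-1$ acts on $E_2$ by $-1$. Thus $e(a)=e(\eta)$. This is the Bockstein of $v_1\in(E_2/2)^\G$, which is nonzero because $E_2^\G=0$. Now apply Lemma \ref{lem:e}.
\end{proof}

\subsection{Height $2$ at the prime $3$}\label{sec:three}
In this case there are too few variables for Lemma \ref{lem:transfer}, and we use torsion in $\G$ instead.

We recall some of Toda's calculus for $S/3$ \cite{Tod}. Let $m$ be its multiplication, and let $\bar m\colon\Sigma S/3\to S/3\otimes S/3$ satisfy $m\bar m=0$ and $(j\otimes1)\bar m=1$. Then $(1\otimes j)\bar m=\pm1$, and the associator is
\[ m(1\otimes m)-m(m\otimes1)=\pm i\alpha_1(j\otimes j\otimes j). \]
For a map $\phi\colon X/3\to Y/3$ in a $3$-local stable $\infty$-category, put $\theta(\phi)=m(1\otimes\phi)\bar m$. This is the difference of the nullhomotopies of $3\phi$ coming from the source and from the target. So if $\iota$ and $\pi$ are the maps into and out of the cofiber $C\phi$, then
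\begin{equation}\label{eq:cone}
3\cdot\mathrm{id}_{C\phi}=\pm\iota\,\theta(\phi)\,\pi.
\end{equation}
For $x\colon X\to Y/3$, let $\bar x=m(1\otimes x)$ be its extension to $X/3$. Substituting the relations above gives, for $g\colon\Sigma X\to Y/3$,
\begin{equation}\label{eq:theta}
\theta(\bar x)=\pm i\circ(\alpha_1\otimes Y)\circ(jx)\circ j,\qquad\theta(gj)=\pm\bar g.
\end{equation}

\begin{prop}\label{prop:three}
If $p=3$ and $n=2$, then every model is nondegenerate.
\end{prop}
\begin{proof}
Choose $x\in\pi_{11}(\one/3)$ with $jx=\beta_1$. Form the extension of $\Phi x$ in $\cC$, and let $\phi\colon\Sigma^{11}\one/3\to\one/3$ be the corresponding map in $h\cK$. Since $\phi i=x$, we have $\phi=\bar x+gj$ for some $g\in\pi_{12}(\one/3)$, where $\bar x$ is formed in $\cK$. Computing \eqref{eq:cone} in $\cC$ and in $\cK$ by means of \eqref{eq:theta}, and subtracting, gives
\begin{equation}\label{eq:relation}
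\iota\circ\bigl(i(\alpha_1\pm a)\beta_1j\pm\bar g\bigr)\circ\pi=0.
\end{equation}
Suppose that the model is degenerate, so that $e(a)=0$ by Lemma \ref{lem:e}.

Let $H=C_3\times\{\pm1\}\subset\G$. Smash with $E$, and work in modules over the twisted group ring $E\langle H\rangle$. Filter maps by powers of the ideal of maps that are zero on homotopy. The associated spectral sequence has $E_2$-page $\Ext^{s,t}_{E_*\langle H\rangle}$ and is compatible with composition \cite[Chapter IV]{EKMM}. For maps out of $E$ it is the homotopy fixed point spectral sequence. There $\alpha_1$ and $\beta_1$ are detected by classes $\alpha\in H^1(H;E_4)$ and $\beta\in H^2(H;E_{12})$ with $\alpha\beta^3\neq0$ \cite[\S3]{GHMR}. The map $j$ is detected by the integral Bockstein $\delta$. So $x$ is detected by a class $h\in H^1(H;E_{12}/3)$ with $\delta h=\beta$.

There is a short exact sequence
\[ 0\to E_*/3\xrightarrow{\iota}E_*C\phi\xrightarrow{\pi}\Sigma^{12}E_*/3\to0. \]
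On its terms, and on $E_*$, the element $-1$ acts in degree $2r$ by $(-1)^r$. So the groups $\Ext^{s,t}$ between these modules vanish unless $4$ divides $t$. In particular no differential hits filtration $4$.

By \eqref{eq:relation}, $\bar g$ is zero on $E_*$. Hence $g$ has filtration at least $4$; let $[g]\in H^4(H;E_{16}/3)$ be its class. We claim that the classes of $\bar x$ and $\bar g$ act on $H^*(H;E_*/3)$ as the cup products with $h$ and $[g]$. To see this, realize a free resolution of $E_*$ over $E_*\langle H\rangle$, and factor $x$ and $g$ through its first and fourth syzygy objects. The syzygies are even and torsion free, so smashing with $S/3$ realizes the resolution modulo $3$. The classes of $\bar x$ and $\bar g$ are then represented by the same cocycles on the reduced resolution, which proves the claim. Since $gj$ has filtration at least $5$, the connecting map of the short exact sequence is multiplication by $\pm h$.

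By graded commutativity $h^2=0$, so there is $y\in H^1(H;E_*C\phi)$ with $\pi y=h$. The left side of \eqref{eq:relation} is represented in filtration $4$ by $\iota(i\alpha\beta\delta\pm[g])\pi$, so this class is zero. Applying it to $y$ gives $\iota(\alpha\beta^2\pm[g]h)=0$. Therefore $\alpha\beta^2$ is a multiple of $h$ in $H^*(H;E_*/3)$, and $\alpha\beta^2h=0$. But $\delta(\alpha\beta^2h)=\pm\alpha\beta^3\neq0$, a contradiction.
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{thm:main}
If $n^2+n>2p-2$ or $p=2$, then every model is equivalent to $\cK$. In particular, both parts of Theorem \ref{thm:main-intro} hold.
\end{thm}
\begin{proof}
Suppose $p$ is odd. Since $n^2+n$ is even, either $n^2+n\geq2p+2$ or $n(n+1)=2p$, and the second case forces $(p,n)=(3,2)$. So Propositions \ref{prop:odd}, \ref{prop:two} and \ref{prop:three} cover all cases, and every model is nondegenerate. Theorem \ref{thm:reconstruct} gives the first assertion.

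A category as in Theorem \ref{thm:main-intro}(1) is idempotent complete. Its Ind-completion is therefore a model, and it is recovered as the compact objects. A category as in (2) is compactly generated, and restricting the given equivalence to compact objects makes it a model.
\end{proof}

\end{document}
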